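\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\DD}{{\mathbb D}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\VV}{{\mathcal V}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\psh}{PSH}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{The pluripolar hull of a graph is its fine continuation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be holomorphic on a domain $D_1\subset D_2\subset\CC$. We prove that
the graph of $f$ is complete pluripolar in $D_2\times\CC$ if and only if $f$
has no finely holomorphic extension to a point of $D_2\cap\partial D_1$.
More generally, the pluripolar hull of a finely holomorphic curve in a
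pseudoconvex domain is its maximal finely holomorphic continuation, branch
points included. This confirms a conjecture of Wiegerinck.
\end{abstract}

\maketitle

\section{Introduction}

Levenberg, Martin and Poletsky \cite{LMP} expected the graph $\Gamma_f$ of a
holomorphic function over its domain of existence in $\CC$ to be complete
pluripolar, that is, to be the exact $-\infty$ set of a plurisubharmonic
function. Edigarian and Wiegerinck \cite{EW1} disproved this. Whenever
$D_1\subset D_2$ are domains and $D_2\setminus D_1$ has a limit point in $D_2$,
they found an $f$ with domain of existence $D_1$ whose graph is not complete
pluripolar in $D_2\times\CC$. The obstruction is the \emph{pluripolar hull},
defined for $E\subset\Omega$ by
\[
E^*_\Omega=\{x\in\Omega: u(x)=-\infty\text{ for all }u\in\psh(\Omega)
\text{ with }u|_E=-\infty\}.
\]
Further examples, some with hulls of many sheets, appeared in
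\cite{Si,Zw,PW,ESZ}.

Edlund and J\"oricke \cite{EJ} discovered that finely holomorphic continuation
of $f$ produces points of the hull, and Edigarian, El Marzguioui and Wiegerinck
\cite{EEW} proved this in general. The converse was known when
$D_2\setminus D_1$ is polar (\cite{EW2,EW3}, see \cite{EEW}) and for some
explicit functions \cite{W2}. For functions on the disc it was also known that
the projection of the hull is finely open \cite{EJ}. Wiegerinck conjectured
that the hull of a graph is always the graph of the maximal, possibly
multi-valued, fine continuation (\cite{W1}, \cite[Conjecture~1.1]{W2}).
We prove this conjecture. In particular, we determine all functions for which
the phenomenon of \cite{EW1} occurs.

Say that $f$ \emph{extends finely} to $a\in\partial D_1$ if there is a finely
holomorphic $F$ on a fine neighborhood of $a$ such that
$\{z\in D_1:F(z)=f(z)\}$ is not thin at $a$.

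\begin{theorem}\label{thm1}
Let $D_1\subset D_2$ be domains in $\CC$ and let $f$ be holomorphic on $D_1$.
Then $\Gamma_f$ is complete pluripolar in $D_2\times\CC$ if and only if $f$
extends finely to no point of $D_2\cap\partial D_1$.
\end{theorem}

This will follow from a description of the whole hull. A \emph{fine curve} in
$\Omega\subset\CC^N$ is a non-constant finely holomorphic map
$\phi:U\to\Omega$ on a fine domain $U\subset\CC$. We use the same name for its
image. Two fine curves $\phi$, $\tilde\phi$ are \emph{adjacent} if
$\phi(V)=\tilde\phi(\tilde V)$ for some non-empty finely open subsets $V$,
$\tilde V$ of their domains. A \emph{chain} is a finite sequence of fine curves
in $\Omega$ in which consecutive members are adjacent. Its last member is a
\emph{continuation} of the first. Points of $\CC^N$, $N\ge2$, are written as
$(z,w)\in\CC\times\CC^{N-1}$, and a \emph{graph} is a fine curve
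$z\mapsto(z,g(z))$.

\begin{theorem}\label{thm2}
Let $C$ be a fine curve in a pseudoconvex domain $\Omega\subset\CC^N$. Then
$C^*_\Omega$ is the union of all continuations of $C$ in $\Omega$.

More precisely, suppose that $z$ is not constant on $C$. For every
$(z_0,w_0)\in C^*_\Omega$ there is a chain $C,C_1,\dots,C_n$ in which
$C_1,\dots,C_{n-1}$ are graphs and $C_n$ has the form
\begin{equation}\label{branch}
t\mapsto(z_0+t^m,g(t)),\qquad g(0)=w_0,\quad m\ge1.
\end{equation}
For $z_0$ outside a polar set one can take $m=1$.
\end{theorem}

Branch points cannot be left out, as $f(z)=\sqrt z$ shows.

\begin{corollary}\label{cor1}
Let $C$ and $\Omega$ be as in Theorem~\ref{thm2}, with $z$ not constant on $C$.
\begin{enumerate}
\item[(a)] For every $z_0\in\CC$ the set $\{w:(z_0,w)\in C^*_\Omega\}$ is at
most countable.
\item[(b)] The hull $C^*_\Omega$ is path connected, and each of its points lies
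on a fine curve contained in it.
\item[(c)] Every fine curve contained in $C^*_\Omega$ has the same hull as $C$.
\end{enumerate}
\end{corollary}

Part (a) answers a question of Edlund and J\"oricke (Problem~4 in the arXiv
version of \cite{EJ}). Part (b) answers Problems 1 and 2 of Edlund and
El Marzguioui \cite{EE}.

As in Levenberg and Poletsky \cite{LP}, we detect the hull by a pluriharmonic
measure $\omega$. A dimension count shows that almost all fibers of
$\{\omega\ge\delta\}$ are finite. The sum of the $k$ largest values of $\omega$
in a fiber turns out to be subharmonic, after correction on a polar set. By
perturbing this sum we prove that the $k$ points carrying these values move
finely holomorphically. Finally, the maximum principle rules out sheets that
are not connected to $C$. The use of fiberwise maxima and of products of
distances in the fibers comes from the theory of analytic multifunctions,
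cf.~Aupetit and Wermer \cite{AW} and S\l odkowski \cite{Sl}. Rapid rational
approximation was used to bound hulls in \cite{EW2,PW}; Lemma~\ref{count} is an
algebraic counterpart that needs no assumption on $f$.

\section{Finely holomorphic functions}

A set is thin at $a$ if $a$ is not a fine limit point of it. We write q.e.\ for
``outside a polar set'' and put $\DD_R=\{|z|<R\}$. In the lemmas below,
(pluri)subharmonic functions are allowed to be identically $-\infty$. We need
the following known facts, see \cite{AG,F1,F3} and the summaries in
\cite{EEW,FGW}.

\begin{enumerate}
\item[(F1)] The fine topology is locally connected, and fine domains are
arcwise connected \cite{F2}. Polar sets are thin everywhere, have no fine
interior and do not disconnect fine domains. The points of a set at which it is
thin form a polar set. A circle is thin at none of its points. A fine
neighborhood of $a$ contains arbitrarily small circles centered at $a$.
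\item[(F2)] Fine subharmonicity is a finely local property, preserved by finite
maxima and uniform limits. If $Z$ is polar, a bounded finely subharmonic
function on $\CC\setminus Z$ extends to a bounded subharmonic function on $\CC$
\cite[Theorems 9.8 and 9.14]{F1}, so it is constant.
\item[(F3)] A function $F$ is finely holomorphic if every point has a compact
fine neighborhood on which $F$ is a uniform limit of rational functions with
poles off this neighborhood. Equivalently, $F$ and $zF$ are finely harmonic.
Compositions, fine derivatives and holomorphic functions of finely holomorphic
functions are finely holomorphic. If $F'(a)\ne0$, then $F$ has a finely
holomorphic inverse finely near $a$. A bounded finely holomorphic function on a
punctured fine neighborhood of $a$ extends finely holomorphically to $a$.
\item[(F4)] Let $F\not\equiv0$ be finely holomorphic on a fine domain. Then $F$
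has at most countably many zeros, and at each point $a$ we have $F=(z-a)^nF_1$
with $F_1$ finely holomorphic and $F_1(a)\ne0$. If $F$ is not constant, it is a
finely open map and $F'\not\equiv0$.
\item[(F5)] If $\phi$ is a fine curve in $\Omega$, $u\in\psh(\Omega)$ and
$u\circ\phi=-\infty$ on a non-polar set, then $u\circ\phi\equiv-\infty$
\cite[Section 3]{EEW}.
\end{enumerate}

By (F1), finely continuous functions that agree q.e.\ on a finely open set
agree everywhere on it. By (F4), finely holomorphic functions near $a$ that
agree on a set which is not thin at $a$ agree on a fine neighborhood of $a$.

The first lemma replaces the Harnack inequality and the Schwarz lemma.

\begin{lemma}\label{circles}
Let $L\subset\CC$ be a compact set with non-empty fine interior. There exist
disjoint circles $K_1,K_2\subset L$, a point $a\in L$ and $c\in(0,1)$ such that
for every subharmonic $u\le0$ on a neighborhood of $L$:
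\begin{enumerate}
\item[(a)] if $u\le-1$ on one of the circles, then $u\le-c$ on the other;
\item[(b)] if $u\le\log|z-a|+O(1)$ near $a$, then $u\le-c$ on $K_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B\supset L$ be an open disc with Green function $G>0$, and let $b_y$ be
the balayage of $G(\cdot,y)$ on the open set $B\setminus L$. It is
superharmonic, $0\le b_y\le G(\cdot,y)$, and $b_y=G(\cdot,y)$ on
$B\setminus L$. It is classical that $b_y(x)=b_x(y)$, and that
$b_y\not\equiv G(\cdot,y)$ if $B\setminus L$ is thin at $y$ (see e.g.~\cite{AG}).

Put $\gamma_i=G(\cdot,a_i)-b_{a_i}$, where $a_1$ is a fine interior point of
$L$ and $a_2\ne a_1$ is chosen so that
$\gamma_1(a_2)=\gamma_2(a_1)>c_0$ for some $c_0>0$. The function $\gamma_i$ is
subharmonic on $B\setminus\{a_i\}$ and vanishes off $L$. In particular
$a:=a_2\in L$. By (F1) there are disjoint closed discs $\Delta_i\subset B$
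centered at $a_i$ whose boundaries $K_i$ satisfy $K_1\subset\{\gamma_2>c_0\}$
and $K_2\subset\{\gamma_1>c_0\}$.

Let $u\le0$ be subharmonic on an open set $O$ with $L\subset O\subset B$. In
case (b), $u+\gamma_2$ is subharmonic on $O$ and $\le0$ on $O\setminus L$. Hence
$u\le-\gamma_2$, and $u\le-c_0$ on $K_1$. If $u\le-1$ on $K_i$, put
$m_i=\max_{K_i}G(\cdot,a_i)$. The maximum principle on $O\setminus\Delta_i$
gives $u+\gamma_i/m_i\le0$, so $u\le-c_0/m_i$ on the other circle.
\end{proof}

A \emph{finely holomorphic $k$-valued function} is a finely continuous map $A$
from a finely open set to the space of unordered $k$-tuples in $\CC^{N-1}$, such
that $h(A(z))$ is finely holomorphic for every symmetric polynomial
$h(w_1,\dots,w_k)$. The classical Newton--Puiseux argument applies to such
functions.

\begin{lemma}\label{puiseux}
Let $A$ be a finely holomorphic $k$-valued function on a fine domain $V$ whose
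$k$ values are distinct q.e., and let $z_0\in V$. There are $m\ge1$ and finely
holomorphic maps $g_1,\dots,g_k$ on a fine neighborhood of $0$ such that
$A(z_0+t^m)=[g_1(t),\dots,g_k(t)]$. If the points of $A(z_0)$ are distinct, one
can take $m=1$.
\end{lemma}

\begin{proof}
Let $Q(t,y)$ be a monic polynomial in $y$ of degree $k$ whose coefficients are
finely holomorphic near $t=0$. We claim that $Q(t^m,y)$ splits into linear
factors of the same kind for some $m$, and we use induction on $k$.

Suppose $Q(0,\cdot)$ has two distinct roots. Then $Q$ is a product of two such
polynomials of lower degree, because a factorization into coprime monic factors
depends holomorphically on the coefficients. This also shows that $m=1$
suffices if all roots of $Q(0,\cdot)$ are simple. In general, translate $y$ by
a finely holomorphic function so that $Q=y^k+b_2y^{k-2}+\dots+b_k$. If all
$b_\nu$ vanish near $0$, we are done. Otherwise write
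$\min_\nu(\ord_0 b_\nu)/\nu=q/m$ with integers $q\ge0$, $m\ge1$. By (F4) the
polynomial $t^{-qk}Q(t^m,t^qy)$ has finely holomorphic coefficients. At $t=0$
it differs from $y^k$ and its roots have sum zero. So it has two distinct
roots, and the previous case applies. This proves the claim.

Choose $z_1\in V$ such that the points of $A(z_1)$ are distinct, taking
$z_1=z_0$ if possible, and a linear form $\ell$ that separates them. For
$A(z)=[w_1,\dots,w_k]$ put
\[
Q(z,y)=\prod_\nu(y-\ell(w_\nu)),\qquad
P(z,y)=\sum_\nu w_\nu\prod_{\mu\ne\nu}(y-\ell(w_\mu)).
\]
The coefficients are finely holomorphic. The discriminant of $Q$ is non-zero at
$z_1$, hence on a punctured fine neighborhood of $z_0$. Let $y_\nu(t)$ be the
roots of $Q(z_0+t^m,\cdot)$ given by the claim. For $t\ne0$ finely near $0$,
the maps $g_\nu(t)=(P/\partial_yQ)(z_0+t^m,y_\nu(t))$ enumerate
$A(z_0+t^m)$. They are bounded, so they extend to $t=0$. The identity persists
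there by fine continuity.
\end{proof}

\section{The pluriharmonic measure of a graph}

Let $C$ and $\Omega$ be as in Theorem~\ref{thm2}. After permuting coordinates
we may assume that $z$ is not constant on $C$. By (F3) and (F4), $C$ is
adjacent to the graph of a finely holomorphic map $f:U\to\CC^{N-1}$ which is
contained in $C$. Choose a compact set $L\subset U$ with non-empty fine
interior on which $f$ is a uniform limit of rational maps $f_s$ with poles off
$L$. Take $K_1,K_2,a,c$ from Lemma~\ref{circles}, and let $E_i$ be the graph of
$f$ over $K_i$. It is a compact set.

Let $\rho$ be a continuous plurisubharmonic exhaustion of $\Omega$ and put
$\Omega_j=\{\rho<j\}$. We consider only integers $j$ so large that the graph of
$f$ over $L$ lies in $\Omega_{j-2}$. Let $\VV_{i,j}$ be the family of
continuous plurisubharmonic functions $v\le0$ on $\Omega_j$ with $v\le-1$ on
$E_i$. Define
\[
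\omega_{i,j}=-\sup\{v:v\in\VV_{i,j}\}\ \text{ on }\Omega_j,\qquad
\omega_{i,j}=0\ \text{ on }\CC^N\setminus\Omega_j.
\]
The family $\VV_{i,j}$ is closed under maxima and contains $-1$ and $\rho-j$.
Hence $\omega_{i,j}$ is upper semicontinuous on $\CC^N$, takes values in
$[0,1]$, and equals $1$ on $E_i$.

The following lemma is a version of \cite[Theorem 2.4]{LP}.

\begin{lemma}\label{hull}
If $p\in C^*_\Omega$, then $\omega_{1,j}(p)>0$ for some $j$.
\end{lemma}

\begin{proof}
Otherwise, for all large $j$ there is $v_j\in\VV_{1,j}$ with $v_j(p)>-2^{-j}$.
The function $\max\{v_j,\rho-j+1\}$, extended by $\rho-j+1$, is
plurisubharmonic on $\Omega$. It is $\le0$ on $\Omega_{j-1}$ and $\le-1$ on
$E_1$. The sum of these functions is therefore plurisubharmonic, finite at $p$
and $-\infty$ on $E_1$. By (F5) it is $-\infty$ on $C$, a contradiction.
\end{proof}

From now on we fix $j$ and write $\omega_i=\omega_{i,j}$, $\VV_i=\VV_{i,j}$.
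Choose $R\ge1$ such that $\overline{\Omega_j}\subset\DD_R\times W$, where
$W=\{w\in\CC^{N-1}:|w|<R\}$. We have
\begin{equation}\label{compare}
c\,\omega_1\le\omega_2,\qquad c\,\omega_2\le\omega_1 .
\end{equation}
Indeed, let $v\in\VV_2$. For large $s$ the function $v(z,f_s(z))$ is
subharmonic and $\le0$ near $L$, and it is $\le-1+o(1)$ on $K_2$. By
Lemma~\ref{circles}(a), $v\le-c$ on $E_1$. So $v/c\in\VV_1$, which gives the
first inequality. The second is symmetric.

\begin{lemma}\label{count}
For almost every $z\in\CC$, all the sets $\{w:\omega_i(z,w)\ge\delta\}$ with
$\delta>0$ and $i=1,2$ are finite.
\end{lemma}

\begin{proof}
By \eqref{compare} it suffices to treat $\omega_1$. Fix $\delta>0$ and one
coordinate $y$ of $w$. Let $Y\subset\DD_R$ be the set of $z$ for which $y$
takes infinitely many values on $\{w:\omega_1(z,w)\ge\delta\}$. We have to show
that $Y$ has area zero.

Fix $d\ge1$. Consider polynomials $P(z,y)$ of degree at most $n$ in $z$ and at
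most $d$ in $y$, normalized so that the largest modulus of a coefficient is
$1$. On $\{|z|,|y|\le R\}$ they are bounded by $\beta_n=(n+1)(d+1)R^{n+d}$.
There are more than $nd$ coefficients, so for each $s$ we can choose $P$ such
that $P(z,y(f_s(z)))$ vanishes to order at least $nd$ at $a$. For large $s$,
Lemma~\ref{circles}(b) gives $|P(z,y(f_s(z)))|\le\beta_ne^{-cnd}$ on $K_1$.
Letting $s\to\infty$ along a subsequence, we obtain a normalized $P_n$ with
$|P_n|\le\beta_ne^{-cnd}$ on $E_1$. Thus
$\max\{(cnd)^{-1}\log(|P_n|/\beta_n),-1\}\in\VV_1$, and hence
\begin{equation}\label{small}
|P_n|\le\beta_ne^{-c\delta nd}\quad\text{on }\{\omega_1\ge\delta\}.
\end{equation}

Among the coefficients of $P_n$ as a polynomial in $y$, choose one, $q_n(z)$,
that has a coefficient of modulus $1$. For $z\in Y$, apply Lagrange
interpolation at $d+1$ fixed values of $y$ for which \eqref{small} holds. This
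gives $|q_n(z)|\le\mathrm{const}(z)\,\beta_ne^{-c\delta nd}$ for all $n$. With
$\log^-x=\max\{-\log x,0\}$ we get
\begin{equation}\label{liminf}
\liminf_{n\to\infty}\frac1n\log^-|q_n(z)|\ge c\delta d-\log R,\qquad z\in Y.
\end{equation}
On the other hand, write
$q_n=\alpha\prod_\mu(z-\zeta_\mu)/\max\{1,|\zeta_\mu|\}$. There are at most $n$
factors, and in each of them the moduli of the coefficients add up to at most
$2$. So $|\alpha|\ge2^{-n}$. The integral of
$\log^-(|z-\zeta|/\max\{1,|\zeta|\})$ over $\DD_R$ is bounded uniformly in
$\zeta\in\CC$. Therefore the integral of $\frac1n\log^-|q_n|$ over $\DD_R$ is at
most a constant $\kappa$ that depends only on $R$. By \eqref{liminf} and Fatou's
lemma, $Y$ has outer measure at most $\kappa/(c\delta d-\log R)$ for all large
$d$. Now let $d\to\infty$.
\end{proof}

In the rest of this section and in the next one we fix $i$ and drop it from
$\omega_i,\VV_i,E_i,K_i$.

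\begin{lemma}\label{maxp}
Let $O\subset\CC^N$ be bounded and open, and let $\psi$ be plurisubharmonic
near $\overline O$. If $\omega+\psi\le0$ on
$T=\partial O\cup(E\cap\overline O)$, then $\omega+\psi\le0$ on $O$.
\end{lemma}

\begin{proof}
Approximate $\psi$ from above by a decreasing sequence of continuous
plurisubharmonic functions and subtract a small constant. As $\omega$ is upper
semicontinuous and $T$ is compact, this reduces the lemma to the case where
$\psi$ is continuous and $\omega+\psi<0$ on $T$. Then $\psi\le-\tau$ on
$\overline O$ for some $\tau>0$, which settles the points outside $\Omega_j$.

Where $\rho>j-\tau$ on $T\cap\Omega_j$, the function $\rho-j\in\VV$ exceeds
$\psi$. The rest of $T\cap\Omega_j$ is compact, and near each of its points
some member of $\VV$ exceeds $\psi$. Taking a finite maximum we find $v\in\VV$
with $v>\psi$ on $T\cap\Omega_j$. The function equal to $\max\{v,\psi\}$ on
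$O\cap\Omega_j$ and to $v$ on $\Omega_j\setminus O$ belongs to $\VV$. Hence
$\psi\le-\omega$ on $O\cap\Omega_j$.
\end{proof}

For a function $\psi$ of $(z,w_1,\dots,w_k)$ put
\[
M_k\psi(z)=\max_{w_1,\dots,w_k\in\overline W}
\Big(\sum_{\nu=1}^k\omega(z,w_\nu)+\psi(z,w_1,\dots,w_k)\Big).
\]

\begin{lemma}\label{fiber}
Let $B\subset\CC$ be open and let $\psi$ be plurisubharmonic on
$B\times(\CC^{N-1})^k$.
\begin{enumerate}
\item[(a)] If $B\cap K=\varnothing$, then $M_k\psi$ is subharmonic on $B$.
\item[(b)] If $k=1$ and $\omega+\psi\le0$ on $E\cap(B\times W)$, then
$\max\{M_1\psi,0\}$ is subharmonic on $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
These functions are upper semicontinuous. Let $k=1$, let $\Delta\Subset B$ be a
disc, and let $h$ be a harmonic polynomial with $M_1\psi\le h$ on
$\partial\Delta$. Then $\omega+\psi-h\le0$ on
$\partial\Delta\times\overline W$. For $w\in\partial W$ we have
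$\omega(\cdot,w)=0$, so the same inequality holds on
$\overline\Delta\times\partial W$ by the maximum principle. In case (a),
Lemma~\ref{maxp} with $O=\Delta\times W$ gives $M_1\psi\le h$ on $\Delta$. In
case (b) we assume in addition that $h\ge0$ on $\partial\Delta$. Then $h\ge0$
on $\Delta$, so $\omega+\psi-h\le0$ on $E\cap\overline O$, and
Lemma~\ref{maxp} applies again.

For $k>1$, consider $\max_{w_1\in\overline W}(\omega(z,w_1)+\psi)$ as a function
of $(z,w_2,\dots,w_k)$. It is upper semicontinuous. On complex lines where $z$
is not constant it is subharmonic by the case $k=1$. On the other lines it is
an upper semicontinuous supremum of subharmonic functions. So it is
plurisubharmonic, and (a) follows by induction.
\end{proof}

\section{Fine analytic structure}

The next theorem is the core of the paper.

\begin{theorem}\label{structure}
For all $z\in\CC\setminus K$ and $\delta>0$ the set
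$\{w:\omega(z,w)\ge\delta\}$ is finite. Moreover, there is a polar set $Z$ with
the following property. For each $z_0\in\CC\setminus K$ there are arbitrarily
small $\delta>0$ for which one can find $k\ge0$, a fine neighborhood $V$ of
$z_0$ and a finely holomorphic $k$-valued function $A$ on $V$ such that:
\begin{enumerate}
\item[(a)] for $z\in V\setminus Z$ the $k$ points of $A(z)$ are distinct, and
they are exactly the points $w$ with $\omega(z,w)>\delta$;
\item[(b)] every $w$ with $\omega(z_0,w)>\delta$ occurs in $A(z_0)$.
\end{enumerate}
\end{theorem}

For $k=0$ we understand $A$ to be empty.

\begin{proof}
Throughout, $z$ ranges over $\CC\setminus K$.

\smallskip
\emph{Step 1. All fibers are finite.}
Let $\psi$ be continuous and plurisubharmonic on $\CC\times(\CC^{N-1})^k$.
Define $S_k\psi$ like $M_k\psi$, but as a supremum over pairwise distinct points
$w_1,\dots,w_k\in\overline W$. The function
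\[
\Lambda=\sum_{\mu<\nu}\log\frac{|w_\mu-w_\nu|}{2R}
\]
is plurisubharmonic and $\le0$ on $\overline W^k$, and
$M_k(\psi+\eta\Lambda)$ increases to $S_k\psi$ as $\eta\downarrow0$. By
Lemma~\ref{fiber}(a) and the Brelot--Cartan theorem, the upper semicontinuous
regularization $S_k^*\psi$ is subharmonic, locally bounded and equal to
$S_k\psi$ q.e.

Put $\sigma_k=S^*_k0$ and $\sigma_0=0$. We have $0\le\sigma_k/k\le1$, and
$\sigma_k/k\to0$ almost everywhere by Lemma~\ref{count}. The sub-mean value
inequality over discs and dominated convergence give
\begin{equation}\label{sublinear}
\sigma_k(z)/k\to0\quad\text{for every }z\in\CC\setminus K.
\end{equation}
If $\{w:\omega(z,w)\ge\delta\}$ were infinite, we would have
$\sigma_k(z)\ge k\delta$ for all $k$. This proves the first assertion.

\smallskip
\emph{Step 2. The $k$ highest points move finely continuously.}
The functions $\lambda_k=\sigma_k-\sigma_{k-1}$ are finely continuous. For q.e.\
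$z$ the sequence $\lambda_1(z),\lambda_2(z),\dots$ lists the positive values of
$\omega(z,\cdot)$ in decreasing order and with repetitions, followed by zeros
if there are only finitely many. Hence $\lambda_k\ge\lambda_{k+1}\ge0$
everywhere, and $\lambda_k\le\sigma_k/k\to0$ by \eqref{sublinear}.

The set $V_k=\{\lambda_k>\lambda_{k+1}\}$ is finely open and contained in
$\overline\DD_R$. For q.e.\ $z\in V_k$ the set
\[
A_k(z)=\{w:\omega(z,w)\ge\lambda_k(z)\}\subset W
\]
has exactly $k$ points, and the sum of $\omega(z,\cdot)$ over it is
$\sigma_k(z)$. The sum over any other set of $k$ points is at most
$\sigma_k(z)-(\lambda_k(z)-\lambda_{k+1}(z))$. Consequently, if $\psi$ as in
Step~1 is symmetric in $w_1,\dots,w_k$ and $|\psi|<\theta/2$ on
$\overline\DD_R\times\overline W^k$, then
\begin{equation}\label{key}
S_k^*\psi(z)=\sigma_k(z)+\psi(z,A_k(z))
\quad\text{q.e.\ on }\{\lambda_k-\lambda_{k+1}>\theta\}.
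\end{equation}

Let $h(w_1,\dots,w_k)$ be a symmetric polynomial, and take for $\psi$ small
multiples of its real and imaginary parts. By \eqref{key}, $h(A_k(z))$ agrees
q.e.\ on $\{\lambda_k-\lambda_{k+1}>\theta\}$ with a finely continuous
function. These functions are compatible for different $\theta$, so the same is
true on $V_k$. Countably many symmetric polynomials embed the compact space of
unordered $k$-tuples in $\overline W$ into a countable product of planes.
Therefore, after defining or changing $A_k$ on a polar set, we obtain a finely
continuous map $A_k$ from $V_k$ to this space. Both sides of \eqref{key} are now
finely continuous, so \eqref{key} holds everywhere on the indicated set.

Let $Z$ be a polar set outside which all the $\lambda_k$ and $A_k$ have the
descriptions in terms of $\omega$ given above.

\smallskip
\emph{Step 3. They move finely holomorphically.}
Formula \eqref{key} admits only small $\psi$. We will use small functions that
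are very steep near one point. For $r>0$ and $\zeta\in\CC$ put
\[
\chi_r(\zeta)=
\begin{cases}
\max\{\re\zeta,\ r\log(e^2|\zeta|/r)\},&|\zeta|\le r,\\
r\log(e^2|\zeta|/r),&|\zeta|>r.
\end{cases}
\]
Near $|\zeta|=r$ the logarithmic term is the larger one, so $\chi_r$ is
continuous and subharmonic. Also $\chi_r(\zeta)=\re\zeta$ for
$|\zeta|\le re^{-3}$, and $\chi_r\to0$ locally uniformly as $r\to0$.

Let $h(z,w_1,\dots,w_k)$ be a polynomial that is symmetric in
$w_1,\dots,w_k$. The function $H(z)=h(z,A_k(z))$ is finely continuous on $V_k$.
Fix $z_1\in V_k$, a number $\theta$ with
$0<\theta<\lambda_k(z_1)-\lambda_{k+1}(z_1)$, and any $n\ge1$. If $r$ is small
enough, \eqref{key} applies to $\psi=n\chi_r(h-H(z_1))$. On the fine
neighborhood of $z_1$ where $\lambda_k-\lambda_{k+1}>\theta$ and
$|H-H(z_1)|<re^{-3}$, we get
\[
S_k^*\psi=\sigma_k+n\re(H-H(z_1)).
\]
As $z_1$ is arbitrary, $\sigma_k/n+\re H$ is finely subharmonic on $V_k$. Let
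$n\to\infty$. Since $\sigma_k$ is bounded, $\re H$ is finely subharmonic by
(F2). The same applies to $-h$ and $\pm ih$, so $H$ is finely harmonic. It
also applies to $zh$, so $zH$ is finely harmonic. By (F3), $H$ is finely
holomorphic. Thus $A_k$ is a finely holomorphic $k$-valued function.

\smallskip
\emph{Step 4. Proof of (a) and (b).}
Take any $\delta>0$ different from all the numbers $\lambda_k(z_0)$. With
$\lambda_0=+\infty$, there is $k\ge0$ such that $z_0$ belongs to the finely open
set $V=\{\lambda_{k+1}<\delta<\lambda_k\}$. Then (a) holds with $A=A_k$.

Suppose that $\omega(z_0,w_0)>\delta$ but $w_0$ does not occur in $A(z_0)$. Put
\[
\psi(w)=\eta\sum_{w'\in A(z_0)}\log\frac{|w-w'|}{2R},
\]
with $\eta>0$ so small that $\omega(z_0,w_0)+\psi(w_0)>\delta$. Then
$M_1\psi(z_0)>\delta$. We have $\psi\le0$ on $\overline W$, and $\psi<-1$ at
all points of $A(z)$ when $z$ is finely near $z_0$. By (a),
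$M_1\psi(z)\le\delta$ for all such $z\notin Z$. This is impossible, because
$M_1\psi$ is subharmonic, hence finely continuous.
\end{proof}

\section{Continuation inside the hull}

We now use both circles. Let $Z$ be the union of the polar sets that
Theorem~\ref{structure} provides for $\omega_1$ and $\omega_2$. From here on
$\omega=\omega_1$, $K=K_1$ and $E=E_1$. A \emph{sheet} is the graph of a finely
holomorphic map $g$ on a fine domain $V\subset\CC\setminus Z$ with
$\inf_V\omega(z,g(z))>0$. We denote it by $g$ as well. Sheets are fine curves
in $\Omega_j$. We have:

\begin{enumerate}
\item[$(*)$] For every $z_1\notin Z$ and $\eps>0$ there are a fine domain
$V\ni z_1$ and disjoint sheets $g_1,\dots,g_k$ over $V$ ($k\ge0$) such that
$\omega\le\eps$ at all other points over $V$.
\end{enumerate}

To see this, choose $i$ with $z_1\notin K_i$, apply Theorem~\ref{structure} to
$\omega_i$ with $\delta<c\eps$, and split $A$ by Lemma~\ref{puiseux} with
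$m=1$. Then use \eqref{compare}.

By $(*)$, every point of $\{\omega>0\}$ over $\CC\setminus Z$ lies on a sheet.
Moreover, two sheets through the same point $(z_1,w_1)$ coincide finely near
$z_1$. Indeed, if $\eps$ in $(*)$ is small, their values lie on the disjoint
sheets $g_\nu$, and fine continuity forces both to follow the one through
$(z_1,w_1)$.

\begin{lemma}\label{connect}
Every sheet is joined to the graph of $f$ by a chain of graphs in $\Omega$.
\end{lemma}

\begin{proof}
Call a sheet \emph{good} if it is so joined, and \emph{bad} otherwise. Sheets
that meet are adjacent, so a good sheet never meets a bad one.

\smallskip
\emph{Step 1. A sheet through a point $(z_1,f(z_1))$ of $E$ is good.}
Apply $(*)$ with $\eps=1/2$. Since $\omega=1$ on $E$, for each $z\in K\cap V$
the value $f(z)$ is one of the $g_\nu(z)$. The circle $K$ is not thin at $z_1$,
so $f$ agrees with one $g_\nu$ on a set that is not thin at $z_1$. Hence
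$f=g_\nu$ finely near $z_1$. This sheet is good and passes through
$(z_1,f(z_1))$.

\smallskip
\emph{Step 2. If $g$ is a bad sheet, then $\omega(z,g(z))$ is finely
subharmonic.}
Let $\delta>0$ be the infimum of this function, and let $z_1$ be a point in the
domain of $g$. Apply $(*)$ with $\eps=\delta/2$, numbering the sheets so that
$g=g_1$ finely near $z_1$. Choose a linear form $\ell$ of norm at most $1/(2R)$
that separates the points $g_\nu(z_1)$, and put
\[
\psi(w)=\eta\sum_{\nu=2}^k\log|\ell(w-g_\nu(z_1))|.
\]
Here $\eta>0$ is so small that $\psi(g(z_1))>-\delta/2$. Note that $\psi\le0$ on
$\overline W$.

We claim that $\omega+\psi\le0$ on the part of $E$ over a small disc $B$ around
$z_1$. If $z_1\notin K$, this part is empty. If $z_1\in K$, then Step~1 shows
that $f(z_1)=g_\nu(z_1)$ for some $\nu\ge2$. So $\psi(f(z_1))=-\infty$, and the
claim follows from the continuity of $f$ on $K$. By Lemma~\ref{fiber}(b),
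$u=\max\{M_1\psi,0\}$ is subharmonic on $B$.

Over a small fine neighborhood of $z_1$ we have $\omega+\psi>\delta/2$ on $g$,
$\omega+\psi\le0$ on $g_2,\dots,g_k$, and $\omega+\psi\le\delta/2$ at all other
points with $w\in\overline W$. Thus
\[
\omega(z,g(z))=u(z)-\psi(g(z))
\]
on this neighborhood. The last term is finely harmonic near $z_1$, and the
assertion follows.

\smallskip
\emph{Step 3. There are no bad sheets.}
Fix $\eps>0$. For $z\notin Z$ let $s(z)$ be the supremum of $\eps$ and of all
values $\omega(z,w)$ at points $(z,w)$ lying on bad sheets. On a set $V$ as in
$(*)$, the function $s$ is the maximum of $\eps$ and of the functions
$\omega(z,g_\nu(z))$ with $g_\nu$ bad. By Step~2 and (F2), $s$ is finely
subharmonic on $\CC\setminus Z$. It is bounded, hence constant, and it equals
$\eps$ for $|z|>R$. So $\omega\le\eps$ on every bad sheet. As $\eps$ is
arbitrary, no bad sheet exists.
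\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
By (F5), the property $u=-\infty$ passes from a fine curve to any adjacent one.
So all continuations of $C$ lie in $C^*_\Omega$. This is the known inclusion
from \cite{EEW}.

Conversely, let $p=(z_0,w_0)\in C^*_\Omega$. By Lemma~\ref{hull} we can choose
$j$ with $\omega_1(p)>0$. If $z_0\notin Z$, then $p$ lies on a sheet, and
Lemma~\ref{connect} gives the required chain with $m=1$. The union of the sets
$Z$ over all $j$ is polar, which accounts for the last assertion of the theorem.

For arbitrary $z_0$, choose $i$ with $z_0\notin K_i$. By \eqref{compare},
$\omega_i(p)>0$. Apply Theorem~\ref{structure} to $\omega_i$ with
$\delta<\omega_i(p)$. By part (b) of that theorem and Lemma~\ref{puiseux}, there
is a fine curve \eqref{branch} such that $g(t)$ occurs in $A(z_0+t^m)$ for all
$t$. Shrinking its domain, we may assume that it lies in $\Omega$. Choose
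$t_1\ne0$ in its domain with $z_0+t_1^m\notin Z$. Finely near $t_1$ the curve is
a graph, and on this graph $\omega_i>\delta$ by part (a). By \eqref{compare},
this graph is a sheet. So the curve is adjacent to a sheet, and
Lemma~\ref{connect} completes the chain.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor1}]
(a) By Lemma~\ref{hull}, $C^*_\Omega$ is covered by the countably many sets
$\{\omega_{1,j}\ge1/n\}$. All their fibers are finite, by
Theorem~\ref{structure} and \eqref{compare}.

(b) Let $\phi:U\to\Omega$ be a fine curve. By (F1) and (F3), each point of $U$
has an arcwise connected fine neighborhood on which $\phi$ is continuous in the
Euclidean topology. So the preimages of the path components of $\phi(U)$ are
finely open, and $\phi(U)$ is path connected. Adjacent curves meet, and (b)
follows from Theorem~\ref{thm2}.

(c) Let $C'\subset C^*_\Omega$ be a fine curve. By (a) and (F4), $z$ is not
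constant on $C'$. So $C'$ is adjacent to the graph of a map $g$ which it
contains. By Lemma~\ref{hull}, there are $j$ and $\eps>0$ such that
$S=\{z:\omega_{1,j}(z,g(z))>\eps\}$ is not polar. Choose $z_1\in S\setminus Z$
at which $S$ is not thin. By $(*)$, $g$ agrees with a sheet on a set that is
not thin at $z_1$, hence finely near $z_1$. By Lemma~\ref{connect}, $C'$ is a
continuation of $C$. So $C$ and $C'$ have the same continuations, and therefore
the same hull.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Let $\Omega=D_2\times\CC$, and let $f$ now denote the function in the theorem.
Suppose that $f$ has a fine extension $F$ to $a\in D_2\cap\partial D_1$. We may
assume that $F$ is defined on a fine domain in $D_2$. It agrees with $f$ on a
non-polar set, so $(a,F(a))\in(\Gamma_f)^*_\Omega\setminus\Gamma_f$ by (F5).
Hence $\Gamma_f$ is not complete pluripolar.

Conversely, suppose that $\Gamma_f$ is not complete pluripolar in $\Omega$. By
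Zeriahi's theorem \cite{Ze}, a pluripolar subset of a pseudoconvex domain is
complete pluripolar if it is of type $F_\sigma$ and $G_\delta$ and equals its
hull. As $\Gamma_f$ is locally closed, $(\Gamma_f)^*_\Omega\ne\Gamma_f$. By
Theorem~\ref{thm2}, some chain starting with $\Gamma_f$ has a member that is
not contained in $\Gamma_f$. Let $\phi=(\phi_1,\phi_2):T\to\Omega$ be the first
such member, and let $T_0$ be the fine interior of $\phi^{-1}(\Gamma_f)$. Then
$\varnothing\ne T_0\ne T$. It follows that $\phi_1$ is not constant and that the
fine boundary $S$ of $T_0$ in $T$ is not empty.

For $t\in S$ we have $\phi_1(t)\in D_2\cap\overline{D_1}$. If $\phi_1(t)$ were in
$D_1$, then $\phi_2$ and $f\circ\phi_1$ would agree on a set that is not thin
at $t$, hence finely near $t$. This would give $t\in T_0$. Thus
$\phi_1(S)\subset D_2\cap\partial D_1$.

If $\phi_1'(t)\ne0$ for some $t\in S$, then $\phi_2\circ\phi_1^{-1}$, formed
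with a local inverse at $t$, is a fine extension of $f$ to $\phi_1(t)$.
Otherwise $S$ is countable by (F4). Then $T\setminus S$ is finely connected, so
$T\setminus S=T_0$. Take $t\in S$ and a fine neighborhood $T'$ of $t$ such that
$T'\cap S=\{t\}$ and $\phi_2$ is bounded on $T'$. By (F4), $\phi_1(T')$ is a
fine neighborhood of $a=\phi_1(t)$. The set $\phi_1(T')\setminus\{a\}$ lies in
$D_1$, and $f$ is bounded on it. By (F3), $f$ extends finely to $a$.
\end{proof}

\begin{remark}
The series $\sum c_n/(z-a_n)$ of \cite{EW1} converge uniformly on a compact fine
neighborhood of a boundary point, so they extend finely there, as observed in
\cite{EJ,EEW}. They can be unbounded near every boundary point. For this reason
Theorem~\ref{thm1} does not require $F=f$ on all of $D_1$ near $a$, as the
definition in \cite{EJ} does. Theorem~\ref{thm2} has no analogue for arbitrary
pluripolar sets: Edlund and El Marzguioui \cite{EE} constructed non-trivial
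pluripolar hulls in $\CC^2$ that contain no fine curve.
\end{remark}

\end{document}
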